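\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Gap stability without frustration-freeness]{Ground state indistinguishability implies stability of the spectral gap without frustration-freeness}
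\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the bulk spectral gap of a finite-range quantum spin system on $\bZ^\nu$ survives small extensive perturbations whenever its ground states with arbitrary boundary conditions are locally indistinguishable. The result holds in every dimension. It assumes neither frustration-freeness, nor a finite-volume gap, nor translation invariance, and the perturbed system again has indistinguishable ground states. Conversely, a stable gap above an invertible ground state forces indistinguishability, so the two properties are equivalent in all invertible phases. As an application, the decorated hexagonal AKLT models with decoration at least $5$, and all their small perturbations, have exactly one infinite-volume ground state.
\end{abstract}

\maketitle

\section{Introduction}

A gapped ground state represents a phase of matter only if its gap persists when the interaction is changed slightly everywhere. Such a change is unbounded in the thermodynamic limit, and the gap alone does not control it. The ordered states of the Ising ferromagnet are gapped, yet an arbitrarily weak field turns one of them into a false vacuum. In general, a gap only guarantees that a dressed version of the state is long-lived \cite{YL}. The accepted explanation is that instability comes from competing ground states which can be told apart locally. One therefore expects a gap to be stable when the ground states are locally indistinguishable.

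This expectation is a theorem for frustration-free models, whose ground states minimize each interaction term separately. Bravyi, Hastings and Michalakis \cite{BHM,BH} proved it for commuting interactions, using the quasi-adiabatic continuation of Hastings and Wen \cite{HW}. Michalakis and Zwolak \cite{MZ} removed commutativity, and Nachtergaele, Sims and Young \cite{NSY2,NSY3} extended the theory, in particular to the bulk gap of the infinite system. These results need two hypotheses besides frustration-freeness and the gap. One is an indistinguishability condition, called local topological quantum order (LTQO). The other is a lower bound on the gaps of finite-volume Hamiltonians. Lucia, Moon and Young \cite{LMY} verified LTQO for the AKLT models \cite{AKLT} on decorated hexagonal lattices, which were known to be gapped \cite{ALLNY}. This gave a stable gapped phase for a non-commuting interaction in two dimensions. Jackson, Nachtergaele and Young \cite{JNY} have since treated the hexagonal and Lieb lattices; see also \cite{Kas}.

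Frustration-freeness is a fine-tuned property, and the perturbations allowed by these theorems destroy it. Other approaches to stability rely on a special structure as well, such as a product reference state \cite{Y06,FP} or a quadratic fermionic Hamiltonian \cite{H19,DS}. The obstacle to a general result is that the energy of a frustrated system is not a sum of non-negative local pieces which vanish in the ground state. There are then no local ground state projections against which a perturbation can be compared.

In this work we prove stability for general finite-range interactions in any dimension. We assume a bulk gap, and we assume that a state which minimizes the energy in a region, for whatever boundary condition, is close to the bulk ground state well inside that region. We call the second property \emph{local indistinguishability} (LI). We show that the perturbed system is again gapped and satisfies LI. We also show that LI is necessary for stability whenever the ground state is invertible, a class which includes the trivial and the symmetry-protected phases. To our knowledge, this is the first stability theorem for general frustrated interactions in arbitrary dimension.

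Conditions of the type LI have so far appeared as conclusions. Yarotsky \cite{Y05} proved one for weakly interacting spins. Henheik, Teufel and Wessel \cite{HTW} recast it as a strong form of the principle that local perturbations perturb locally. Bachmann, De Roeck, Donvil and Fraas \cite{BDDF} derived that principle for invertible frustration-free ground states from LTQO and a local gap; see \cite{CMS} for long-range interactions. They suggested that it should extend to small perturbations of such models, and our results confirm this for finite-range models on $\bZ^\nu$. They also pointed out that it fails in the presence of anyons, since a boundary condition can force one into the bulk. Our main theorem therefore says nothing about frustrated models with anyons. For frustration-free models, with or without anyons, the method removes the need for a decay rate in LTQO (Remark~\ref{rem:ff}).

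The proof replaces local Hamiltonians by the largest energy that a quantum channel in a given region can extract from a state. Suppose a state differs from the ground state in a region $X$. We first minimize its energy in a shell around $X$. By LI, the new state looks like the ground state in the middle of the shell. This lets us swap the interior of the shell with that of a second copy of the ground state, at almost no change of total energy. The second copy is now excited, so by the bulk gap it has gained energy, and the first copy has lost that amount. In this way the bulk gap takes over the role of the local gap. An iteration over length scales then shows that the energy controls the total number of local excitations, as in the classical Peierls condition. Stability follows from this bound by the spectral flow.

Section~\ref{sec:main_results} contains the definitions and results. In Section~\ref{sec:stability} we deduce stability of the gap from the Peierls bound. Section~\ref{sec:gs} develops the swap argument, and Section~\ref{sec:peierls} proves the Peierls bound. Section~\ref{sec:LI} proves that LI persists and that it is necessary. Standard locality estimates and the argument specific to the AKLT model are in the Appendix.

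\section{Setup and main results}\label{sec:main_results}

We equip $\bZ^\nu$ with the maximum metric. For an integer $r\ge0$ let $X^r=\{y:\dist(y,X)\le r\}$ and $b_x(r)=\{x\}^r$. Each site carries a Hilbert space of dimension at most $q$. Other periodic lattices are included by treating a unit cell as a site. Let $\cA$ be the quasi-local algebra and $\cA_X$ the subalgebra supported in $X$. We write $\|\vp\|_X$ for the norm of a functional $\vp$ restricted to $\cA_X$, and
\[
\Delta_X(A):=\inf_{B\in\cA_X}\|A-B\|.
\]

A \emph{decay function} is a function $f(r)=Ce^{-ar^\theta}$ with $C,a>0$ and $0<\theta\le1$. An \emph{interaction} with decay function $f$ is a family $H=(h_x)_{x\in\bZ^\nu}$ of self-adjoint elements of $\cA$ with
\[
\|h_x\|\le f(0),\qquad \Delta_{b_x(r)}(h_x)\le f(r)\qquad\text{for all }x,r.
\]
It has \emph{finite range} if there is $r_0\ge1$ with $h_x\in\cA_{b_x(r_0)}$ for all $x$. For local $A$ we set $[H,A]:=\sum_x[h_x,A]$, and $\tau_t$ denotes the dynamics generated by $i[H,\cdot\,]$.

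\begin{definition}
A state $\vp$ on $\cA$ is a \emph{ground state of $H$ in} a finite set $\Lambda$ if $\vp(A^*[H,A])\ge0$ for all $A\in\cA_\Lambda$. It is a \emph{ground state} if this holds for all finite $\Lambda$. A ground state $\omega$ has \emph{gap} $\gamma>0$ if
\begin{equation}\label{eq:gap}
\omega(A^*[H,A])\ge\gamma\left(\omega(A^*A)-|\omega(A)|^2\right)\qquad\text{for all local }A.
\end{equation}
\end{definition}

Let $\Omega$ be the cyclic vector in the GNS representation of a ground state $\omega$. We omit the representation from the notation. The GNS Hamiltonian is defined on the core of local vectors by $H_\omega A\Omega=[H,A]\Omega$. Condition \eqref{eq:gap} says that $H_\omega\ge\gamma(1-|\Omega\rangle\langle\Omega|)$, and it implies that $\omega$ is pure \cite[Section~5.3]{BR}. For $A=A^*\in\cA$, the form inequality $A\le H_\omega$ is equivalent to $\omega(B^*AB)\le\omega(B^*[H,B])$ for all local $B$.

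\begin{definition}[Local Indistinguishability]\label{def:LI}
The pair $(H,\omega)$ satisfies \emph{LI} if there is a function $G$, decaying faster than every power, such that
\begin{equation}\label{eq:LI}
\|\vp-\omega\|_X\le|X|\,G(\ell)
\end{equation}
for every finite $X$, every $\ell\ge1$, and every ground state $\vp$ of $H$ in $X^\ell$.
\end{definition}

For example, take a finite-volume Hamiltonian containing all terms of $H$ that meet $X^\ell$, and add any self-adjoint operator supported outside $X^\ell$. Every ground state of the sum is a ground state of $H$ in $X^\ell$. Note also that LI makes $\omega$ the only ground state of $H$.

An automorphism is \emph{locally generated} if it is the value at some $s\in[0,1]$ of the solution of
\begin{equation}\label{eq:LGA}
\tfrac{d}{ds}\alpha_s(A)=-i\alpha_s([\mathcal K(s),A]),\qquad\alpha_0=\id,
\end{equation}
where the interactions $\mathcal K(s)$ have a common decay function and piecewise norm-continuous terms. A state $\omega$ is \emph{invertible} if, for some state $\omega^{\rm aux}$ of a second spin system on $\bZ^\nu$, one has $\omega\otimes\omega^{\rm aux}=\omega_0\circ\alpha$ with $\omega_0$ a pure product state and $\alpha$ locally generated.

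A \emph{filter} is an even function $w\ge0$ with $\int w=1$ and $w(t)\le Ce^{-\sqrt{|t|}}$, whose Fourier transform has compact support. By Bernstein's inequality $w'\in L^1$. Given a gap $\gamma$, we fix a filter with $\int w(t)e^{itE}dt=0$ for $|E|\ge\gamma/2$, see \cite{BMNS}, and set
\begin{equation}\label{eq:filters}
\cF(A)=\int w(t)\tau_t(A)\,dt,\qquad \cI(A)=\int w(t)\int_0^t\tau_u(A)\,du\,dt.
\end{equation}
For an interaction $V=(v_x)$, let $\cF_s,\cI_s$ be these maps for the dynamics of $H+sV$. The \emph{spectral flow} $\alpha_s$ is the solution of \eqref{eq:LGA} with $\mathcal K(s)=(\cI_s(v_x))_x$. As in \cite{NSY3,LMY}, we call the gap of $(H,\omega)$ \emph{stable} if for every interaction $V$, and some filter, the state
\[
\omega_s:=\omega\circ\alpha_s
\]
is a gapped ground state of $H+sV$ for all sufficiently small $s\ge0$.

\begin{theorem}[Spectral Gap Stability]\label{thm:stability}
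Let $H$ be a finite-range interaction on $\bZ^\nu$, let $\omega$ be a ground state with gap $\gamma$, and assume LI. For every decay function $f$ there is $K\ge1$ such that the following hold for all interactions $V$ with decay function $f$ and all $0\le s\le1/(2K)$.
\begin{enumerate}
\item[(i)] The state $\omega_s$ is a ground state of $H+sV$ with gap $(1-Ks)\gamma$.
\item[(ii)] The pair $(H+sV,\omega_s)$ satisfies LI. In particular, $\omega_s$ is the only ground state of $H+sV$.
\end{enumerate}
\end{theorem}

Thus the hypotheses define an open set among the interactions of any given range. The next result shows that they cannot be weakened within any phase in which they hold for one model.

\begin{theorem}[Necessity of Indistinguishability]\label{thm:converse}
Let $\omega$ be a gapped ground state of an interaction $H$, and assume that the gap is stable. If $\omega$ is invertible, then $(H,\omega)$ satisfies LI. The same holds if the product state $\omega_0$ in the definition of invertibility is replaced by the gapped ground state of any finite-range interaction satisfying LI.
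\end{theorem}

In particular, \emph{a finite-range interaction with an invertible gapped ground state has a stable gap if and only if it satisfies LI}. Applying Theorem~\ref{thm:converse} and then Theorem~\ref{thm:stability} also gives LI for all small perturbations of any stable finite-range model with an invertible ground state. This is the extension proposed in \cite{BDDF}. We carry it out for the models of \cite{LMY}.

\begin{corollary}\label{cor:AKLT}
Let $H$ be the AKLT interaction on the hexagonal lattice with $d\ge5$ spins added to each edge, and let $V$ be any interaction. For all sufficiently small $s\ge0$, the interaction $H+sV$ has exactly one ground state. This state is gapped and satisfies LI.
\end{corollary}

The gap in this corollary is due to \cite{LMY}. Uniqueness was shown there for $s=0$ among frustration-free states.

Both theorems rest on one estimate. A \emph{channel in} a finite set $\Lambda$ is a map $\Phi(A)=\sum_jk_j^*Ak_j$ on $\cA$, with $k_j\in\cA_\Lambda$ and $\sum_jk_j^*k_j=1$. These maps form a compact convex set. The energy lost when $\vp$ is replaced by $\vp\circ\Phi$ is the expectation of
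\begin{equation}\label{eq:D}
D(\Phi):=\sum_x\big(h_x-\Phi(h_x)\big)=-\sum_jk_j^*[H,k_j],\qquad \|D(\Phi)\|\le C|\Lambda|.
\end{equation}
The \emph{extractable energy} is
\[
e_\Lambda(\vp):=\max\{\vp(D(\Phi)):\Phi\text{ a channel in }\Lambda\}.
\]
It is non-negative and increases with $\Lambda$. States for which it vanishes are called strongly locally passive in quantum thermodynamics \cite{FFH,Alh}. We say that an interaction $V$ \emph{annihilates} $\Omega$ if $v_x\Omega=0$ for all $x$.

\begin{theorem}[Peierls Bound]\label{thm:peierls}
Let $(H,\omega)$ be as in Theorem~\ref{thm:stability}. For every decay function $f$ and every $n\ge1$ there is $K$ with the following property. If $V$ has decay function $f$ and annihilates $\Omega$, then for all states $\vp$, finite sets $Y$ and $\ell\ge1$,
\begin{equation}\label{eq:peierls_local}
\sum_{x\in Y}|\vp(v_x)|\le K\left(e_{Y^\ell}(\vp)+|Y|^2\ell^{-n}\right).
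\end{equation}
Moreover, for all finite $Y$,
\begin{equation}\label{eq:peierls}
\pm\sum_{x\in Y}v_x\le KH_\omega.
\end{equation}
\end{theorem}

\begin{remark}
The proofs of Theorem~\ref{thm:peierls} and Theorem~\ref{thm:stability}(i) use \eqref{eq:LI} only when $X$ is a cubic shell, or the union of a cube and a concentric shell. They also need only $G(\ell)=O(\ell^{-n_0})$ for one exponent $n_0$ depending on $\nu$.
\end{remark}

Unless stated otherwise, $(H,\omega)$ satisfies the hypotheses of Theorem~\ref{thm:stability} from now on. The labels (Q1)--(Q5) refer to the standard facts listed in Section~\ref{app:locality}.

\section{Stability of the gapped ground state}\label{sec:stability}

We first show that Theorem~\ref{thm:peierls} implies stability. As in \cite{BH,MZ,NSY3}, the spectral flow turns the perturbation into one that annihilates the unperturbed ground state.

\begin{proof}[Proof of Theorem~\ref{thm:stability}(i)]
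Fix a finite set $Y$ and replace $V$ by $V_Y=\sum_{x\in Y}v_x$. In the GNS representation of $\omega$, the perturbed dynamics is generated by $H(s)=H_\omega+sV_Y$. The spectral flow is $\alpha_s(A)=W_s^*AW_s$, where $W_s'=i\cI_s(V_Y)W_s$ and $W_0=1$. The unitaries $W_s$ have bounded commutator with $H_\omega$, and $i[H(s),\cI_s(V_Y)]=\cF_s(V_Y)-V_Y$ by \eqref{eq:filters}. Differentiating in $s$ therefore gives
\begin{equation}\label{eq:conjugated}
W_s^*H(s)W_s=H_\omega+\int_0^s\alpha_u(\cF_u(V_Y))\,du.
\end{equation}

Let $[0,s_1]\subseteq[0,1]$ be the largest interval on which the bottom of the spectrum of $H(s)$ is a simple eigenvalue, at distance at least $\gamma/2$ from the rest. For $u\le s_1$ the eigenvector is $W_u\Omega$ by (Q4). The choice of $w$ then gives $\cF_u(v_x)W_u\Omega=\omega_u(v_x)W_u\Omega$. Hence, for $0<s\le s_1$, the operators
\[
\tilde v_x:=\frac1s\int_0^s\big(\alpha_u(\cF_u(v_x))-\omega_u(v_x)\big)\,du,\qquad x\in Y,
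\]
annihilate $\Omega$. By (Q1) and (Q2) they have a decay function that depends only on $H$, $w$ and $f$. Let $K\ge1$ be the corresponding constant in \eqref{eq:peierls}, and put $E(s)=\int_0^s\omega_u(V_Y)du$. Then \eqref{eq:conjugated} yields
\begin{equation}\label{eq:formbound}
W_s^*H(s)W_s-E(s)=H_\omega+s\sum_{x\in Y}\tilde v_x\ge(1-Ks)H_\omega.
\end{equation}
The left side annihilates $\Omega$, so the gap of $H(s)$ is at least $(1-Ks)\gamma$. If $s_1<1/(2K)$, the gap at $s_1$ would exceed $\gamma/2$, and the interval could be extended because $V_Y$ is bounded. Thus $s_1\ge1/(2K)$ for every $Y$.

Let $s\le1/(2K)$ and let $B$ be local. Evaluating \eqref{eq:formbound} in the vector $\alpha_s(B)\Omega$ gives
\begin{equation}\label{eq:relative}
\omega_s(B^*[H+sV,B])\ge(1-Ks)\,\omega\big(\alpha_s(B)^*[H,\alpha_s(B)]\big)
\end{equation}
with $V_Y$ in place of $V$. As $Y\uparrow\bZ^\nu$, the spectral flows converge strongly and satisfy uniform locality bounds. By (Q2) and (Q3) both sides converge, so \eqref{eq:relative} holds for $V$ itself. By \eqref{eq:gap}, its right side is at least $(1-Ks)\gamma\,(\omega_s(B^*B)-|\omega_s(B)|^2)$.
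\end{proof}

\section{Local ground states and extraction of energy}\label{sec:gs}

Condition LI concerns states from which no energy can be extracted. In this section we use the bulk gap to extend it to states from which little energy can be extracted.

We call a quantity \emph{negligible} if, for some $p$ and every $n$, it is bounded by $C_n|X|^p\ell^{-n}$, uniformly in all states and channels involved. The symbol $\ep(X,\ell)$ stands for a negligible quantity and may change from line to line. Since $|X^\ell|\le(2\ell+1)^\nu|X|$, negligibility is preserved under multiplication by $|X^\ell|$ and under replacing $X$ by $X^{k\ell}$ for fixed $k$. It is also preserved under taking square roots, and under replacing $\ell$ by $\lfloor\ell/k\rfloor$ or $\lfloor\sqrt\ell\rfloor$.

\subsection{The extractable energy}
Part (a) below is a form of the variational characterization of ground states \cite[Section~6.2]{BR}.

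\begin{lemma}\label{lem:e}
The following hold for any interaction $H$ and any state $\vp$.
\begin{enumerate}
\item[(a)] $\vp$ is a ground state in $\Lambda$ if and only if $e_\Lambda(\vp)=0$.
\item[(b)] If $\Phi$ is a channel in $\Lambda$, then $e_\Lambda(\vp)\ge\vp(D(\Phi))+e_\Lambda(\vp\circ\Phi)$. In particular, if $\Phi$ attains $e_\Lambda(\vp)$, then $\vp\circ\Phi$ is a ground state in $\Lambda$.
\item[(c)] If $\omega$ is a ground state, then $D(\Phi)\le H_\omega$ for every channel $\Phi$ in a finite set.
\item[(d)] If $H$ has range $r_0$ and $\dist(\Lambda,\Lambda')>2r_0$, then $e_{\Lambda\cup\Lambda'}(\vp)\ge e_\Lambda(\vp)+e_{\Lambda'}(\vp)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A ground state in $\Lambda$ has $e_\Lambda(\vp)=0$ by \eqref{eq:D}. Conversely, let $e_\Lambda(\vp)=0$. The unitaries $e^{itB}$ with $B=B^*\in\cA_\Lambda$ and $t\to0$ show that $\vp([H,\cdot\,])$ vanishes on $\cA_\Lambda$. The channel with Kraus operators $\sqrt tA$ and $(1-tA^*A)^{1/2}$ then has $\vp(D(\Phi))=-t\vp(A^*[H,A])+O(t^2)$. This proves (a).

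Parts (b) and (d) follow from the identity $D(\Phi\circ\Psi)=D(\Phi)+\Phi(D(\Psi))$. For (d), note that $\Phi(D(\Psi))=D(\Psi)$ if $\Phi$ and $\Psi$ are channels in $\Lambda$ and $\Lambda'$. Finally, (c) follows from
\[
\omega(B^*D(\Phi)B)=\omega(B^*[H,B])-\sum_j\omega\big((k_jB)^*[H,k_jB]\big).\qedhere
\]
\end{proof}

\subsection{Swapping a region between two copies of the ground state}
Consider two copies of the system. Write $\tilde\cA_X=\cA_X\otimes\cA_X$ and $\tilde\Omega=\Omega\otimes\Omega$. For finite $X$, let $\sigma_X\in\tilde\cA_X$ be the unitary that exchanges the two copies of $X$. We show that $\sigma_X$ can be corrected near $X$ so that it almost fixes $\tilde\Omega$. The link between factorization and local implementations of the exchange goes back to D'Antoni and Longo \cite{DL}.

\begin{lemma}\label{lem:uhlmann}
Let $X\subset Y$ be finite. Suppose that on $\cA_{X\cup Y^c}$ the state $\omega$ is within distance $\eta$ of a product of a state on $\cA_X$ and a state on $\cA_{Y^c}$. Then there is a unitary $u\in\tilde\cA_{Y\setminus X}$ with $\|u\sigma_X\tilde\Omega-\tilde\Omega\|\le2\sqrt\eta$.
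\end{lemma}

\begin{proof}
Two copies of such a product state are invariant under $\sigma_X$. So the states defined by $\tilde\Omega$ and $\sigma_X\tilde\Omega$ on $\tilde\cA_{X\cup Y^c}$ are within distance $4\eta$. Since $\omega$ is pure, the doubled GNS space is the tensor product of the two copies of the Hilbert space of $Y\setminus X$ and a space on which $\tilde\cA_{X\cup Y^c}$ acts irreducibly. The reduced density matrices of the two vectors on the latter space differ by at most $4\eta$ in trace norm, so their fidelity is at least $1-2\eta$. Uhlmann's theorem \cite{U} gives $u$ with $\ip{\tilde\Omega,u\sigma_X\tilde\Omega}\ge1-2\eta$.
\end{proof}

\begin{proposition}\label{prop:swap}
For every finite $X$ and $\ell\ge1$ there is a unitary $u\in\tilde\cA_{X^\ell\setminus X}$ such that $U=u\sigma_X$ satisfies $\|U\tilde\Omega-\tilde\Omega\|\le\ep(X,\ell)$.
\end{proposition}

\begin{proof}
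We may assume $\ell\ge6r_0$. Put $Y=X^\ell$. We verify the hypothesis of Lemma~\ref{lem:uhlmann} in three steps.

\emph{Large distances.} By the exponential clustering theorem \cite{HK,NS} there are $C,\mu>0$ such that
\[
|\omega(AB)-\omega(A)\omega(B)|\le C|Y|e^{-\mu L}\|A\|\|B\|,\qquad A\in\cA_Y,\quad B\in\cA_{(Y^L)^c}.
\]
Expand an element of $\cA_{Y\cup(Y^L)^c}$ in the at most $q^{2|Y|}$ matrix units of $\cA_Y$. This shows that on this algebra $\omega$ is within $\eta_1=C|Y|q^{2|Y|}e^{-\mu L}$ of a product state. We choose $L=\lceil(2\ln q+2)|Y|/\mu\rceil$, so that $\eta_1\le Ce^{-|Y|}\le Ce^{-\ell}$. Let $Z=Y^L\setminus Y$. Lemma~\ref{lem:uhlmann} gives $U_1=u_1\sigma_Y$ with $u_1\in\tilde\cA_Z$ and $\|U_1\tilde\Omega-\tilde\Omega\|\le2\sqrt{\eta_1}$.

\emph{Intermediate distances.} Let $m=\lfloor\ell/3\rfloor$ and $\Lambda=X^m\cup Z^m$. Sum the terms of $H$ that meet $\Lambda$ and take the normalized partial trace over $\Lambda^c$. As $\dist(X^m,Z^m)>2r_0$, the result is the sum of an operator in $\cA_{X^m}$ and one in $\cA_{Z^m}$. It therefore has a ground state which is a product over these two sets. The tensor product $\vp$ of this state with the tracial state on $\Lambda^c$ is a ground state of $H$ in $\Lambda$. By LI,
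\[
\eta_2:=\|\vp-\omega\|_{X\cup Z}\le|Y^L|\,G(m).
\]
This is negligible because $|Y^L|\le C|Y|^{\nu+1}$.

\emph{Combining the two.} For $O\in\cA_{X\cup Y^c}$, the operator $O'=U_1^*(1\otimes O)U_1$ belongs to $\cA_{X\cup Z}\otimes\cA_{Y^c}$. Hence
\[
|\omega(O)-(\vp\otimes\omega)(O')|\le(4\sqrt{\eta_1}+\eta_2)\|O\|.
\]
If $O=AB$ with $A\in\cA_X$ and $B\in\cA_{Y^c}$, then $O'=(A\otimes1)\,u_1^*(1\otimes B)u_1$. Since $\vp$ is a product over $X$ and $Z$, the state $O\mapsto(\vp\otimes\omega)(O')$ is a product over $X$ and $Y^c$. Lemma~\ref{lem:uhlmann} completes the proof.
\end{proof}

\subsection{A transfer lemma}
The next lemma moves an excitation into the second copy. It is stated for a second interaction $H'$, as this will be needed in Section~\ref{sec:LI}. We write $D'$ and $e'$ for the quantities associated with $H'$.

\begin{lemma}\label{lem:transfer}
Let $H'$ be an interaction that has $\omega$ as a ground state. For every finite $X$ and $\ell\ge1$ there is a channel $\Psi$ in $X^{3\ell}$ with the following property. If $\vp$ is a ground state of $H$ in the shell $X^{5\ell}\setminus X$, and $A=A^*\in\cA_X$ satisfies $A\le H'_\omega$, then
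\[
\vp(D'(\Psi))\ge\vp(A)-\ep(X,\ell).
\]
The error does not depend on $A$.
\end{lemma}

\begin{proof}
Let $N=X^{3\ell}\setminus X^{2\ell}$ and $M=X^{4\ell}\setminus X^\ell$. Take $U=u\sigma_{X^{2\ell}}$ with $u\in\tilde\cA_N$ from Proposition~\ref{prop:swap}, and define
\[
\Psi(B)=(\id\otimes\omega)\big(U^*(B\otimes1)U\big).
\]
Let $\tilde H$ have the terms $h'_x\otimes1+1\otimes h'_x$, and put $J=U^*[\tilde H,U]$. Then $\|J\|\le C|X^{3\ell}|$, and
\begin{equation}\label{eq:balance}
\vp(D'(\Psi))=(\vp\otimes\omega)\big(U^*[1\otimes H',U]\big)-(\vp\otimes\omega)(J).
\end{equation}
Let $\xi$ be the GNS vector of $\vp$. The first term on the right is the expectation of $1\otimes H'_\omega$ in the vector $U(\xi\otimes\Omega)$. It is therefore at least $(\vp\otimes\omega)(U^*(1\otimes A)U)$. This equals $\vp(A)$, since $U^*(1\otimes A)U=A\otimes1$.

It remains to show that $|(\vp\otimes\omega)(J)|$ is negligible. Replace each $h'_x$ by a best approximation in $\cA_{b_x(r_x)}$, where $r_x=\max\{\lfloor\ell/2\rfloor,\dist(x,X^{3\ell})-1\}$. This changes $J$ by $\ep(X,\ell)$. If the box $b_x(r_x)$ misses $N$, it lies inside $X^{2\ell}$ or outside $X^{3\ell}$. In both cases the corresponding term of $\tilde H$ commutes with $U$, because it is symmetric in the two copies. If the box meets $N$, it is contained in $M$, and conjugation by $U$ preserves $\tilde\cA_M$. Hence $J$ is within $\ep(X,\ell)$ of $\tilde\cA_M$.

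Since $M^\ell\subseteq X^{5\ell}\setminus X$, LI gives $\|\vp-\omega\|_M\le|M|G(\ell)$. So $(\vp\otimes\omega)(J)$ differs negligibly from $(\omega\otimes\omega)(J)$. Ground states are invariant, so $(\omega\otimes\omega)([\tilde H,U])=0$ and
\[
|(\omega\otimes\omega)(J)|=\big|\ip{(U-1)\tilde\Omega,[\tilde H,U]\tilde\Omega}\big|\le\|J\|\,\|U\tilde\Omega-\tilde\Omega\|\le\ep(X,\ell).\qedhere
\]
\end{proof}

The following estimate replaces both the LTQO and the local gap assumption of the frustration-free theory.

\begin{proposition}\label{prop:robust}
For every state $\vp$, finite set $X$ and $\ell\ge1$,
\[
\frac\gamma4\|\vp-\omega\|_X^2\le e_{X^\ell}(\vp)+\ep(X,\ell).
\]
\end{proposition}

\begin{proof}
It suffices to prove this with $X^{5\ell}$ in place of $X^\ell$. Let $t=\frac12\|\vp-\omega\|_X>0$, and choose $B=B^*\in\cA_X$ with $\|B\|\le1$ and $\vp(B)-\omega(B)=2t$. A unit vector $\psi$ with energy $E=\ip{\psi,H_\omega\psi}$ satisfies
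\[
\ip{\psi,B\psi}-\omega(B)\le2\sqrt{1-|\ip{\psi,\Omega}|^2}\le2\sqrt{E/\gamma}\le\frac E{\gamma t}+t.
\]
Thus $A:=\gamma t(B-\omega(B)-t)$ satisfies $A\le H_\omega$ and $\vp(A)=\gamma t^2$.

Let $\Theta$ attain the extractable energy of $\vp$ in $X^{5\ell}\setminus X$. Then $\vp\circ\Theta$ is a ground state in this shell, and it agrees with $\vp$ on $\cA_X$. Lemma~\ref{lem:e}(b) and Lemma~\ref{lem:transfer} with $H'=H$ give
\[
e_{X^{5\ell}}(\vp)\ge e_{X^{5\ell}}(\vp\circ\Theta)\ge\gamma t^2-\ep(X,\ell).\qedhere
\]
\end{proof}

\section{The Peierls bound}\label{sec:peierls}

Proposition~\ref{prop:robust} has an additive error, which cannot be summed over the lattice. We will bound this error by a small operator that annihilates $\Omega$ and lives on a larger scale, and then iterate.

We first fix some parameters. It suffices to prove Theorem~\ref{thm:peierls} for $n>6\nu+2$. Set
\[
\kappa=\tfrac12\,4^{-n},\qquad\delta=\kappa/68,\qquad c=1/(\gamma\delta).
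\]
Let $\zeta(t)=t\chi(t)$, where $0\le\chi\le1$ is smooth, supported in $[-1,1]$, and equal to $1$ on $[0,\frac12]$. Then $\zeta(0)=0$, $|\zeta|\le1$, and $\zeta(t)\ge t$ for all $t\le\frac12$. The Fourier representation of $\zeta$ gives $\|\zeta(A)-\zeta(B)\|\le C_\zeta\|A-B\|$ for self-adjoint $A,B$. Fix $\beta\ge1$ with $4^\beta\ge2C_\zeta/\kappa$, and define
\[
\cN(x,R)=\left\{v=v^*\in\cA:\ v\Omega=0,\ \|v\|\le1,\ \Delta_{b_x(r)}(v)\le\delta(R/r)^\beta\text{ for all }r\ge R\right\}.
\]
In this section, constants, decay functions and the meaning of ``large $R$'' may depend on these parameters. They do not depend on $x$, $R$, $Y$, $\ell$, or on the choice of $v\in\cN(x,R)$.

\subsection{One length scale}
We begin with a local test for excitations that costs little energy to perform.

\begin{lemma}\label{lem:Q}
For large $R$ and every $x$ there is $Q_x=Q_x^*\in\cA$ with
\[
Q_x\Omega=0,\qquad\|Q_x\|\le2,\qquad\|[H,Q_x]\|\le\frac{\delta}{2c},\qquad\|v-vQ_x\|\le3\delta\quad\text{for all }v\in\cN(x,R).
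\]
Moreover, for a decay function $f$,
\begin{equation}\label{eq:Qtail}
\Delta_{b_x(r)}(Q_x)\le R^\nu f(r-3R),\qquad r\ge3R.
\end{equation}
\end{lemma}

\begin{proof}
Take $U$ from Proposition~\ref{prop:swap} with $X=b_x(2R)$ and $\ell=R$, and put $P_0=\frac12(\id\otimes\omega)(U+U^*)$. This is a self-adjoint contraction in $\cA_{b_x(3R)}$, and $\omega(P_0)\to1$ as $R\to\infty$. For $A\in\cA_X$ we have $(A\otimes1)U=U(1\otimes A)$, and likewise for $U^*$. The Schwarz inequality for $\id\otimes\omega$ therefore gives
\begin{equation}\label{eq:AP}
\|AP_0\|\le\|A\Omega\|,\qquad A\in\cA_{b_x(2R)}.
\end{equation}
Let $T=\max\{1,2c\|w'\|_1/\delta\}$, which does not depend on $R$, and define
\[
P=\int w(t)\tau_{Tt}(P_0)\,dt,\qquad Q_x=\omega(P_0)-P.
\]
The gap gives $P\Omega=\omega(P_0)\Omega$. Integration by parts gives $\|[H,P]\|\le\|w'\|_1/T$, and \eqref{eq:Qtail} follows from (Q1).

Let $v\in\cN(x,R)$, and choose $v_0=v_0^*\in\cA_{b_x(R)}$ with $\|v-v_0\|\le\delta$. Then $\|\tau_t(v_0)\Omega\|=\|v_0\Omega\|\le\delta$. By \eqref{eq:AP},
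\[
\|v\,\tau_t(P_0)\|\le\delta+\|\tau_{-t}(v_0)P_0\|\le2\delta+2\Delta_{b_x(2R)}(\tau_{-t}(v_0)).
\]
By (Q1), the last term tends to zero as $R\to\infty$, uniformly for bounded $t$. The left side never exceeds $1$. Hence $\|vP\|\le2\delta+o(1)$, and $\|v-vQ_x\|\le1-\omega(P_0)+\|vP\|\le3\delta$ for large $R$.
\end{proof}

To a channel $\Phi$ in $b_x(2R)$ with Kraus operators $k_j$ we associate the operator
\begin{equation}\label{eq:lambda}
\lambda_x:=-\re\sum_j(k_jQ_x)^*[H,k_jQ_x]=Q_xD(\Phi)Q_x-\re\big(Q_x[H,Q_x]\big).
\end{equation}
It is the rate of energy loss under a dissipative evolution with jump operators $k_jQ_x$. These annihilate $\Omega$, and so does $\lambda_x$.

\begin{lemma}\label{lem:onestep}
For large $R$ and every $v\in\cN(x,R)$, there are a channel $\Phi$ in $b_x(2R)$ and an operator $v'\in\cN(x,4R)$ such that
\[
v\le c\lambda_x+\kappa v'.
\]
\end{lemma}

\begin{proof}
Let $\vp$ be any state and $t=\|\vp-\omega\|_{b_x(R)}$. Approximating $v$ by $v_0$ as above and using $\omega(v)=0$, we get $\vp(v)\le(1+\delta)t+2\delta\le t+4\delta$. Since $t\le\delta+t^2/(4\delta)$, Proposition~\ref{prop:robust} with $\ell=R$ shows that for large $R$
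\[
\vp(v)\le c\,e_{b_x(2R)}(\vp)+6\delta.
\]
In other words, $\max_\vp\min_\Phi\vp(v-cD(\Phi))\le6\delta$. This function is affine and continuous in each variable, and the states and the channels form compact convex sets. By the minimax theorem there is a single $\Phi$ with
\[
v\le cD(\Phi)+6\delta.
\]
Lemma~\ref{lem:Q} gives $\|v-Q_xvQ_x\|\le9\delta$ and $c\|Q_x[H,Q_x]\|\le\delta$. Therefore
\[
v\le cQ_xD(\Phi)Q_x+33\delta\le c\lambda_x+34\delta=c\lambda_x+\kappa/2.
\]

The operator $y=v-c\lambda_x$ thus satisfies $y\le\kappa/2$ and $y\Omega=0$. Put $v'=\zeta(y/\kappa)$. Then $y\le\kappa v'$, $v'\Omega=0$ and $\|v'\|\le1$.

It remains to bound the tails of $v'$. The operator $D(\Phi)$ is supported in $b_x(2R+2r_0)$ and has norm at most $CR^\nu$. By \eqref{eq:Qtail}, (Q1) and (Q2), there is thus a decay function $f_1$ with $\Delta_{b_x(r)}(\lambda_x)\le f_1(r)$ for $r\ge4R$; powers of $R$ are absorbed because $R\le r$. For large $R$ we have $cf_1(r)\le\delta(R/r)^\beta$ for all $r\ge4R$. For such $r$,
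\[
\Delta_{b_x(r)}(v')\le\frac{C_\zeta}\kappa\Delta_{b_x(r)}(y)\le\frac{2C_\zeta}\kappa\,\delta(R/r)^\beta\le\delta(4R/r)^\beta.\qedhere
\]
\end{proof}

\subsection{Summation over the lattice}
We now run the dissipative processes at all $x\in Y$ simultaneously, for a time so short that they barely interfere.

\begin{lemma}\label{lem:sum}
Let $R$ be large, $\ell\ge4R$, and $Y$ finite. For each $x\in Y$ let $\lambda_x$ be given by \eqref{eq:lambda} for some channel in $b_x(2R)$. Then there are $v''_x\in\cN(x,4R)$ such that, for every state $\vp$,
\[
c\sum_{x\in Y}\vp(\lambda_x)\le cR^{6\nu+2}\left(e_{Y^\ell}(\vp)+C|Y|^2\ell^{-n}\right)+\kappa\sum_{x\in Y}\vp(v''_x).
\]
\end{lemma}

\begin{proof}
Let $k_{x,j}$, $j\ge1$, be the Kraus operators at $x$. Attach to each $x\in Y$ an auxiliary space with orthonormal basis $|0\rangle,|1\rangle,|2\rangle,\dots$, with one vector $|j\rangle$ for each Kraus operator. Put
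\[
g_x=\sum_jk_{x,j}Q_x\otimes|j\rangle\langle0|_x+\text{h.c.},\qquad\cG=R^{-\nu}\sum_{x\in Y}g_x,\qquad a_x=iR^{-\nu}[H,g_x].
\]
Then $\|g_x\|=\|Q_x\|\le2$. Let $\ip{\cdot}_0$ be the partial expectation in the vector $|\mathbf0\rangle=\bigotimes_x|0\rangle_x$. Both $g_x$ and $a_x$ annihilate $\Omega\otimes|\mathbf0\rangle$.

Say that a family $(A_x)$ has \emph{scale $R$} if $\|A_x\|\le f(0)$ and $\Delta_{b_x(rR)}(A_x)\le f(r)$ for all $r$, for a decay function $f$ independent of $R$. By \eqref{eq:Qtail}, $(g_x)$ has scale $R$. If cubes of side $R$ are regarded as single sites, then $\cG$ and $R^{-\nu}H$ become interactions with decay functions independent of $R$. The bounds (Q1) and (Q2) do not depend on the on-site dimensions. Hence $(a_x)$ has scale $R$, and this property is preserved by $[\cG,\cdot\,]$ and by conjugation with $e^{iu\cG}$ for $|u|\le1$.

For $0<t\le1$, the energy removed by the evolution is
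\begin{equation}\label{eq:Dt}
D_t:=\sum_z\left(h_z-\ip{e^{it\cG}h_ze^{-it\cG}}_0\right)=\int_0^t\ip{e^{iu\cG}\,i[H,\cG]\,e^{-iu\cG}}_0\,du,
\end{equation}
and $i[H,\cG]=\sum_{x\in Y}a_x$. Every term of $a_x$ changes the auxiliary state at $x$. So $\ip{a_x}_0=0$, and $\ip{[g_y,a_x]}_0=0$ for $y\ne x$. Consequently
\[
\ip{i[\cG,a_x]}_0=R^{-2\nu}\ip{[g_x,[g_x,H]]}_0=2R^{-2\nu}\lambda_x.
\]
Taylor's formula now gives $D_t=t^2R^{-2\nu}\sum_x\lambda_x-t^3\sum_x\rho_x$, where
\[
\rho_x=\frac1{2t^3}\int_0^t(t-u)^2\,\ip{e^{iu\cG}[\cG,[\cG,a_x]]e^{-iu\cG}}_0\,du.
\]
The $\rho_x$ are self-adjoint, annihilate $\Omega$, and have scale $R$ uniformly in $t$. Choosing $t=R^{-2\nu-1}$, we obtain
\[
\sum_{x\in Y}\lambda_x=R^{6\nu+2}D_t+\frac1R\sum_{x\in Y}\rho_x.
\]
For large $R$, the operators $v''_x:=c\rho_x/(\kappa R)$ belong to $\cN(x,4R)$.

Finally, define $\cG'$ by replacing each $Q_x$ with its normalized partial trace onto $\cA_{b_x(\ell)}$. Then $\Phi'(B)=\ip{e^{it\cG'}Be^{-it\cG'}}_0$ is a channel in $Y^\ell$, and $D(\Phi')$ is given by \eqref{eq:Dt} with $\cG'$ in place of $\cG$. Since $\ell\ge4R$, \eqref{eq:Qtail} and (Q2) give $\|\cG-\cG'\|+\|[H,\cG-\cG']\|\le C|Y|\ell^{-n}$. Also $\|[H,\cG]\|\le C|Y|$. Therefore
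\[
\|D_t-D(\Phi')\|\le\|[H,\cG-\cG']\|+2\|\cG-\cG'\|\,\|[H,\cG]\|\le C|Y|^2\ell^{-n},
\]
and so $\vp(D_t)\le e_{Y^\ell}(\vp)+C|Y|^2\ell^{-n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:peierls}]
Let $R_0$ be such that the preceding lemmas hold for $R\ge R_0$. Fix $\vp$, $Y$ and $\ell$, and set
\[
m(R)=\sum_{x\in Y}\ \sup_{v\in\cN(x,R)}\vp(v)\le|Y|.
\]
Lemmas~\ref{lem:onestep} and~\ref{lem:sum} and the choice $2\kappa=4^{-n}$ give
\[
m(R)\le CR^{6\nu+2}\left(e_{Y^\ell}(\vp)+|Y|^2\ell^{-n}\right)+4^{-n}m(4R),\qquad R_0\le R\le\ell/4.
\]
Let $k\ge0$ be the least integer with $4^kR_0>\ell/4$. Iterating $k$ times,
\[
m(R_0)\le CR_0^{6\nu+2}\sum_{j\ge0}4^{(6\nu+2-n)j}\left(e_{Y^\ell}(\vp)+|Y|^2\ell^{-n}\right)+(4R_0/\ell)^n|Y|.
\]
The series converges. If $V$ annihilates $\Omega$ and has decay function $f$, there is $C_f$ with $\pm v_x/C_f\in\cN(x,R_0)$ for all $x$. This proves \eqref{eq:peierls_local}.

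If $\vp$ is the state of a unit vector $\psi=B\Omega$ with $B$ local, then $e_{Y^\ell}(\vp)\le\ip{\psi,H_\omega\psi}$ by Lemma~\ref{lem:e}(c). Letting $\ell\to\infty$ gives \eqref{eq:peierls}.
\end{proof}

\begin{remark}\label{rem:ff}
The iteration also applies to frustration-free models that violate LI. Let $H$ have finite range, with $h_x\ge0$, and let $\omega$ be a gapped ground state with $\omega(h_x)=0$. Let $H_b$ be the sum of the terms supported in $b=b_x(2R)$, and $P_b$ the projection onto its kernel. Suppose that, uniformly in $x$, we have $H_b\ge R^{-k}(1-P_b)$ for some $k$ and all large $R$, and
\[
\sup\left\{\|P_bAP_b-\omega(A)P_b\|:A\in\cA_{b_x(R)},\ \|A\|\le1\right\}\to0\qquad\text{as }R\to\infty.
\]
For large $R$ and $v\in\cN(x,R)$, the choice $A=v_0^2$ gives $\|vP_b\|\le3\delta$, and so $v\le R^kH_b+6\delta$. Applying $\zeta$ as in Lemma~\ref{lem:onestep} yields $v\le R^kH_b+\kappa v'$ with $v'\in\cN(x,4R)$. Since $\sum_{x\in Y}H_{b_x(2R)}\le CR^\nu H_\omega$, iterating with $n>k+\nu$ proves \eqref{eq:peierls}. Section~\ref{sec:stability} uses nothing else, so the gap is stable. No rate of convergence in LTQO is needed.
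\end{remark}

\section{Indistinguishability of the perturbed ground states}\label{sec:LI}

Theorem~\ref{thm:stability}(ii) and Theorem~\ref{thm:converse} follow from one comparison principle: LI passes from $H$ to any interaction in the same phase whose energy dominates that of $H$. The proof bounds the energy in a region by the energy in a surrounding shell. A comparison of this kind, based on frustration-freeness, is the core of \cite{BDDF}. Our iteration is the hole-filling argument of elliptic regularity theory \cite{W}.

Suppose that $\cA=\cA^1\otimes\cA^2$ describes two spin systems on $\bZ^\nu$, the second possibly trivial. Suppose also that $\omega\circ\alpha=\omega^1\otimes\omega^2$ for a locally generated $\alpha$. Let $(h_x^\circ)$ be the decomposition of $H$ from (Q5), which annihilates $\Omega$. Define an interaction $\hat H$ on $\cA^1$ by
\[
\hat h_x=(\id\otimes\omega^2)\big(\alpha^{-1}(h_x^\circ)\big).
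\]
By the Schwarz inequality, $\omega^1(\hat h_x^2)\le\omega((h_x^\circ)^2)=0$. So $\hat H$ annihilates the GNS vector of $\omega^1$.

\begin{proposition}\label{prop:comparison}
Let $H^1$ be an interaction on $\cA^1$ with gapped ground state $\omega^1$. Assume that for some $K_0>0$
\begin{equation}\label{eq:dominate}
\omega^1(B^*[\hat H,B])\le K_0\,\omega^1(B^*[H^1,B])\qquad\text{for all local }B\in\cA^1.
\end{equation}
Then $(H^1,\omega^1)$ satisfies LI.
\end{proposition}

\begin{proof}
By (Q5) we may assume that $H^1$ annihilates the GNS vector of $\omega^1$. We regard $\cA^1$ as a subalgebra of $\cA$. The interaction $H'$ with terms $h'_x=\alpha(h_x^1)$ then annihilates $\Omega$ and has $\omega$ as a ground state. Throughout the proof, $\vp^1$ is a state on $\cA^1$ and
\[
\vp=(\vp^1\otimes\omega^2)\circ\alpha^{-1}.
\]

\emph{Step 1: a test observable.} Let $Y$ be finite and $\ell\ge2r_0$. We claim that there is $A=A^*\in\cA_{Y^{3\ell}}$ with
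\begin{equation}\label{eq:test}
A\le H'_\omega,\qquad\vp(A)\ge K_0^{-1}e_Y(\vp)-\ep(Y,\ell).
\end{equation}
Let $\Phi$ attain $e_Y(\vp)$, and put $\hat D=(\id\otimes\omega^2)(\alpha^{-1}(D(\Phi)))$. For local $B\in\cA^1$, Lemma~\ref{lem:e}(c) and (Q5) give
\[
\omega^1(B^*\hat DB)=\omega\big(\alpha(B)^*D(\Phi)\alpha(B)\big)\le\sum_x\omega\big(\alpha(B)^*h_x^\circ\,\alpha(B)\big)=\omega^1(B^*[\hat H,B]).
\]
By \eqref{eq:dominate}, $\hat D\le K_0H^1_{\omega^1}$. Tensoring with the identity and applying $\alpha$, we get $\alpha(\hat D)\le K_0H'_\omega$. Moreover, $\vp(\alpha(\hat D))=\vp^1(\hat D)=e_Y(\vp)$. Since $D(\Phi)\in\cA_{Y^\ell}$, the operator $\alpha(\hat D)$ is within $\ep(Y,\ell)$ of $\cA_{Y^{3\ell}}$ by (Q1). To obtain $A$, take a self-adjoint approximation of $\alpha(\hat D)/K_0$ in $\cA_{Y^{3\ell}}$ and subtract the norm of the error.

\emph{Step 2: comparison with a shell.} Let $S=Y^{8\ell}\setminus Y^{3\ell}$ and $S'=Y^{10\ell}\setminus Y^\ell$, so that $S^{2\ell}\subseteq S'$. Let $\Theta$ attain $e_S(\vp)$. Then $\bar\vp=\vp\circ\Theta$ is a ground state of $H$ in $S$, and it agrees with $\vp$ on $\cA_{Y^{3\ell}}$. Apply Lemma~\ref{lem:transfer} to $\bar\vp$ with $X=Y^{3\ell}$. Together with \eqref{eq:test} and Lemma~\ref{lem:e}(b) for $H'$, this gives
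\begin{equation}\label{eq:shell1}
e'_{Y^{10\ell}}(\vp)\ge\vp(D'(\Theta))+K_0^{-1}e_Y(\vp)-\ep(Y,\ell).
\end{equation}
Now $\vp(D'(\Theta))=\sum_x(\vp-\bar\vp)(h'_x)$, and the terms with $x\notin S^\ell$ contribute a negligible amount. To the remaining terms we apply \eqref{eq:peierls_local}, for both $\vp$ and $\bar\vp$. By Lemma~\ref{lem:e}(b) and (d),
\[
e_{S'}(\bar\vp)\le e_{S'}(\vp)\le e_{Y^{10\ell}}(\vp)-e_Y(\vp).
\]
Inserting this in \eqref{eq:shell1}, we find $p$ and, for each $n$, a constant $C_n$ such that
\[
e_Y(\vp)\le C_n\left(e_{Y^{10\ell}}(\vp)-e_Y(\vp)+e'_{Y^{10\ell}}(\vp)+|Y^{10\ell}|^p\ell^{-n}\right).
\]
With $\vartheta=C_n/(1+C_n)<1$, this reads
\begin{equation}\label{eq:holefilling}
e_Y(\vp)\le\vartheta\left(e_{Y^{10\ell}}(\vp)+e'_{Y^{10\ell}}(\vp)+|Y^{10\ell}|^p\ell^{-n}\right).
\end{equation}

\emph{Step 3: iteration.} Now let $\vp^1$ be a ground state of $H^1$ in $X^{3L}$, with $L$ large. Then $\vp^1\otimes\omega^2$ is a ground state of $H^1$ in $X^{3L}$ for the combined system. We first show that
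\begin{equation}\label{eq:almost}
e'_{X^{2L}}(\vp)\le\ep(X,L).
\end{equation}
For a channel $\Phi$ in $X^{2L}$, let $B$ be the column with entries $\alpha^{-1}(k_j)$. It has norm one, and
\[
\vp(D'(\Phi))=-(\vp^1\otimes\omega^2)(B^*[H^1,B]).
\]
By (Q1) and (Q2), replacing $B$ with its normalized partial trace onto $X^{3L}$ changes the right side by $\ep(X,L)$. After this replacement the right side is non-positive. This proves \eqref{eq:almost}.

Put $\ell=\lfloor\sqrt{L/11}\rfloor$ and apply \eqref{eq:holefilling} $\ell$ times, starting from $Y=X^{L+\ell}$. All sets that occur lie in $X^{2L}$. Using $e_\Lambda\le C|\Lambda|$ at the last step, we obtain
\[
e_{X^{L+\ell}}(\vp)\le C\vartheta^\ell|X^{2L}|+C_n\left(e'_{X^{2L}}(\vp)+|X^{2L}|^p\ell^{-n}\right).
\]
As $n$ is arbitrary, the left side is bounded by $\ep(X,L)$. Proposition~\ref{prop:robust} gives $\|\vp-\omega\|_{X^L}\le\ep(X,L)$.

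For $O\in\cA^1_X$ we have $(\vp^1-\omega^1)(O)=(\vp-\omega)(\alpha(O))$. Hence $\|\vp^1-\omega^1\|_X\le\ep(X,L)$ by (Q1). That is, this norm is at most $C_n|X|^{p'}L^{-n}$ for some $p'\ge1$ and all $n$. It is also at most $2$, and therefore at most $2C_n^{1/p'}|X|L^{-n/p'}$. This is LI.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}(ii)]
Apply Proposition~\ref{prop:comparison} with $\cA^2$ trivial, $\alpha=\alpha_s$, $H^1=H+sV$ and $\omega^1=\omega_s$. The left side of \eqref{eq:dominate} equals $\omega(\alpha_s(B)^*[H,\alpha_s(B)])$. So \eqref{eq:dominate} holds with $K_0=2$ by \eqref{eq:relative}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
The product state of unit vectors $\chi_x$ is a ground state with gap $1$ of the interaction with terms $1-|\chi_x\rangle\langle\chi_x|$. A ground state in $\Lambda$ agrees with it on $\cA_\Lambda$, since otherwise resetting a site would lower the energy. So LI holds for this interaction, and it suffices to prove the second statement.

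Write $(H^1,\omega^1)$ for the given stable pair and $(H,\omega)$ for the reference pair satisfying LI. Perturb $H^1$ by $V=-\hat H$, which annihilates the GNS vector $\Omega^1$ of $\omega^1$. For finite $Y$, the operator $H^1_{\omega^1}+sV_Y$ annihilates $\Omega^1$. Hence $\cI_s(v_x)\Omega^1=0$ for every filter, and the spectral flow leaves $\omega^1$ invariant. By (Q3) this remains true as $Y\uparrow\bZ^\nu$. Stability now says that $\omega^1$ is a ground state of $H^1-s\hat H$ for some $s>0$. This is \eqref{eq:dominate} with $K_0=1/s$.
\end{proof}

\section{Appendix}\label{sec:appendix}

\subsection{Quasi-locality estimates}\label{app:locality}
We collect the standard facts used above. For (Q1)--(Q4) see \cite{BMNS,NSY1}, and \cite{NSY3} for their use in a GNS representation.

\smallskip
\noindent(Q1) Let $\cE$ be one of the following maps: the commutator with an interaction, a locally generated automorphism or its inverse, $\tau_t$ for $t$ in a bounded interval, or one of the maps \eqref{eq:filters} for a weight with stretched exponential decay. There is a decay function $f$ such that
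\[
\|\cE(A)\|\le|X|f(0)\|A\|,\qquad\Delta_{X^r}(\cE(A))\le|X|f(r)\|A\|,\qquad A\in\cA_X.
\]
For commutators this is immediate, and in the other cases it follows from the Lieb--Robinson bound. The function $f$ depends only on $\nu$, the decay functions of the interactions, and the weight or time interval. It does not depend on the on-site dimensions. In particular, the bounds hold for matrices with entries in $\cA_X$.

\smallskip
\noindent(Q2) Let $\Pi_X$ be the normalized partial trace onto $\cA_X$, so that $\|A-\Pi_XA\|\le2\Delta_X(A)$. One can apply (Q1) to each term of
\[
A=\Pi_{X^\ell}A+\sum_{r\ge\ell}(\Pi_{X^{r+1}}-\Pi_{X^r})A.
\]
This shows that the maps in (Q1) preserve stretched exponential localization around a site, with a new decay function determined by the old one and by $f$. It also gives, for an interaction $V$,
\[
\|[V,A-\Pi_{X^\ell}A]\|\le C\sum_{r\ge\ell}|X^{r+1}|\,\Delta_{X^r}(A).
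\]
Consequently, commutators with interactions, and inequalities such as \eqref{eq:gap}, extend from local observables to those with stretched exponential tails.

\smallskip
\noindent(Q3) If interactions with a common decay function converge term by term, then the associated dynamics, the maps \eqref{eq:filters}, and the solutions of \eqref{eq:LGA} converge strongly.

\smallskip
\noindent(Q4) Let $H(s)=H(0)+B(s)$ be self-adjoint, with $B(s)$ bounded and continuously differentiable. Suppose that the bottom of the spectrum of $H(s)$ is a simple eigenvalue at distance at least $\gamma/2$ from the rest. Then the solution of $W_s'=i\cI_s(B'(s))W_s$, $W_0=1$, maps the ground state vector of $H(0)$ to that of $H(s)$.

\smallskip
\noindent(Q5) If $\omega$ is a gapped ground state of an interaction $H$, then $h_x^\circ=\cF(h_x)-\omega(h_x)$ defines an interaction that annihilates $\Omega$ and has the same commutators as $H$ \cite{H06,Kit}. Indeed, $\cF(h_x)\Omega=\omega(h_x)\Omega$ by the choice of $w$, and $\sum_x[\tau_t(h_x),A]=\tau_t([H,\tau_{-t}(A)])=[H,A]$. In particular, $\omega(B^*[H,B])=\sum_x\omega(B^*h_x^\circ B)$. The terms $h_x^\circ$ are in general not positive.

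\subsection{The decorated AKLT model}\label{app:AKLT}
We use two results of \cite[Theorems~2.1 and~2.2]{LMY}. For $d\ge5$ the decorated model has a unique frustration-free state $\omega^{(d)}$. This state is gapped, and its gap is stable under perturbations with stretched exponential decay.

\begin{proof}[Proof of Corollary~\ref{cor:AKLT}]
By Theorems~\ref{thm:converse} and~\ref{thm:stability}, it suffices to show that $\omega^{(d)}$ is invertible. We use a path of the kind familiar from the adiabatic preparation of tensor network states \cite{GMC}.

In the valence bond construction \cite{AKLT}, each vertex $v$ of the hexagonal lattice carries a unit vector $\chi_v$ of its spin $3/2$ and three virtual qubits. Each edge $e$ carries a linear map $\Gamma_e$ from its two virtual qubits to its chain of $d$ spins $1$. The transfer operator of the AKLT chain has eigenvalues $1$ and $-1/3$. Accordingly, after normalization, $\Gamma_e^*\Gamma_e$ has eigenvalues $1+3(-1/3)^d$ and $1-(-1/3)^d$. For $d\ge5$ these lie in $[\frac{80}{81},\frac{82}{81}]$.

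Identify the two virtual qubits of $e$ with subspaces of the two end spins of its chain. Put the other spins of the chain in fixed vectors and assign each to one endpoint of $e$, in a periodic way. Absorbing these vectors in the $\chi_v$ makes $\chi=\bigotimes_v\chi_v$ a product state of the physical system. We take the clusters of the two vertices in a unit cell as one site of $\bZ^2$. By the polar decomposition, $\Gamma_e$ is the restriction of $U_eM_e$, where $U_e$ is a unitary on the chain and $M_e>0$ satisfies $\frac{80}{81}\le M_e^2\le\frac{82}{81}$.

For a finite set $Y$ of edges and $s\in[0,1]$, let $M=\prod_{e\in Y}M_e^s$. Let $P_v$ be the orthogonal projection onto $M^{-1}\operatorname{ran}(1-|\chi_v\rangle\langle\chi_v|)$. It is smooth in $s$, and it acts only on $v$ and the three adjacent chains. In the GNS space of $\chi$, the kernel of $H(s)=\sum_vP_v$ is spanned by $M\chi$.

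Projections at non-adjacent vertices commute. For adjacent $v,v'$, the ranges of $P_v$ and $P_{v'}$ are the images of the ranges of two commuting projections under a positive operator involving five edges. The square of this operator has condition number $k\le(82/80)^5<1.14$. Wielandt's inequality, applied on the quotient by the intersection of the two ranges, gives
\[
\|P_vP_{v'}-P_v\wedge P_{v'}\|\le\frac{k-1}{k+1}<\frac1{10}.
\]
By \cite[Lemma~6.3]{FNW}, this implies $P_vP_{v'}+P_{v'}P_v\ge-\frac1{10}(P_v+P_{v'})$. Each vertex has three neighbors, so $H(s)^2\ge\frac7{10}H(s)$ for all $s$ and $Y$.

By (Q4), the spectral flow of this path maps the state of $\chi$ to that of $\prod_{e\in Y}M_e\chi$. By (Q1)--(Q3) it converges to a locally generated automorphism as $Y$ exhausts the edges. Conjugation by $\bigotimes_eU_e$ is locally generated as well. Each AKLT interaction term belongs to one edge $e$, and it annihilates $\prod_{e'\in Y}U_{e'}M_{e'}\chi$ as soon as $e\in Y$. The state obtained from $\chi$ by the two automorphisms is therefore frustration-free, and so it equals $\omega^{(d)}$.
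\end{proof}

\end{document}
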